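\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{rem}[defi]{Remark}
\newtheorem{nota}[defi]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathbb{V}}

\title{Torsion in the Cohomology of Smooth Projective Schemes over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent \textbf{Abstract.} Let $p\geq 13$ be a prime. We prove that there is a scheme $X$, smooth and projective over $\Z$, such that $H^{\ast}(X(\C),\Z)$ has $p$-torsion. The torsion can have arbitrarily large rank, at any finite set of such primes simultaneously. The schemes are compactifications of the moduli spaces of pointed curves of genus two, and the torsion is produced by Saito--Kurokawa classes of level $p$.
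\medskip
\\\indent \textbf{Mathematics Subject Classification}: Primary: 11G35, 14F25. Secondary: 11F75, 14H10, 14L24.\\\indent
\textbf{Key words}: good reduction, torsion in cohomology, moduli of curves, Siegel threefold.

\tableofcontents
\bigskip

\section{Introduction}

The construction of Godeaux and Serre (cf. \cite{Serre}) yields smooth projective varieties with any finite fundamental group, hence with torsion of any order in their cohomology. It rests on Bertini's theorem and does not give schemes which are smooth over all of $Spec(\Z)$. Which smooth projective schemes exist over $\Z$ is a question going back to Grothendieck (cf. \cite{Mazur}, pp. 242--243, and \cite{BMP}, \S 1). Abrashkin and Fontaine showed that their generic fibers have $h^{i,j}=0$ for $i\neq j$, $i+j\leq 3$ (cf. \cite{Abr}, \cite{Fon}). Schr\"oer showed that Enriques surfaces, the most familiar varieties with torsion left open by this result, do not occur (cf. \cite{Schroer}). The standard examples, such as flag varieties and toric varieties, have torsion-free cohomology, and we know of no example with torsion in the literature. Here we show that almost every prime occurs as the order of a torsion class. We construct smooth projective $\Z$-schemes $X_n$ of relative dimension $n+3$, and in \textbf{Theorem \ref{teoMain}} we prove that for every prime $p\geq 13$ there is a constant $c_p>0$ with
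$$\dim_{\F_p}H^{n+3}(X_n(\C),\Z)[p]\geq c_p\, n^4$$
for all large even $n$. Thus every finite abelian group whose exponent is squarefree and has no prime factor below $13$ embeds in the cohomology of a variety over $\Q$ with good reduction everywhere (cf. \textbf{Corollary \ref{corMain}}). Our argument does not reach the primes $p\leq 11$, and it says nothing about torsion in low degrees, such as that of the N\'eron--Severi group.\\

The stack $\overline{\mathcal{M}}_{2,n}$ is smooth and proper over $\Z$, but it has wild stabilizers in small characteristics. We replace it by a quotient with diagonalizable stabilizers, to which Bergh's destackification applies, and obtain $X_n$ (cf. \textbf{Theorem \ref{teoModel}}). The idea of trading subcurves with few special points for singularities is Smyth's in genus one (cf. \cite{Smyth}, and \cite{LP} over $\Z$). Battistella carried it to genus two (cf. \cite{Bat}), and double lines with tails like those we meet appear in \cite{BC}. Invariant theoretic models for one and two marked points are given in \cite{FG} and \cite{JP}. Our study of semistable curves follows the method of Mumford and Gieseker (cf. \cite{Mum}, \cite{Gie}). To find torsion we do not need to know the boundary of $X_n$: we exhibit compactly supported classes, on an open set of curves of compact type, with a nonzero linking number. They come from the Siegel threefold of level $p$. We move them to level one by raising the weight, as is classically done for modular forms modulo $p$ (cf. \cite{AS}), and in the new weight they no longer lift to characteristic zero.

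\begin{nota} The letter $k$ denotes an algebraically closed field of any characteristic, and genus means arithmetic genus. For a linear subspace $W$ of a projective space we set $\ell(W):=\dim W+1$. For a subscheme $Y$ we write $\ell(Y)$ for $\ell$ of the span of $Y_{red}$.\end{nota}

\section{Preliminaries}
\subsection{Quotients over the integers}

In this section and in section \ref{sez:Model} we set $G:=PGL_{n+1,\Z}$. We normalize the Hilbert--Mumford index $\mu$ so that semistability means $\mu\geq 0$.

\begin{teo}\label{teoSeshadri}
(i) Let $G$ act on a projective $\Z$-scheme $H$ with an ample linearized line bundle. The semistable points of the geometric fibers form an open subscheme $H^{ss}$. There is an affine invariant morphism $\pi:H^{ss}\to Q$ to a projective $\Z$-scheme with $\OO_Q=(\pi_{\ast}\OO)^G$.

(ii) If $G$ acts on a finitely generated ring $R$, then $R^G$ is finitely generated. For every stable ideal $J$, each element of $(R/J)^G$ has a power which lifts to $R^G$.

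(iii) Let $\pi:U\to Q$ be an affine invariant morphism of schemes of finite type over $\Z$ with $\OO_Q=(\pi_{\ast}\OO)^G$. If all stabilizers are finite, then $[U/G]$ has finite inertia and coarse space $Q$.
\end{teo}
\proof Cf. \cite{Ses} for (i) and (ii), and \cite{Alper}, Theorems 8.3.2 and 9.1.4, for (iii).\endproof

\begin{lem}\label{lemPerturb} Let $A$ and $A'$ be linearized line bundles on $H$, with $A$ globally generated and $A'$ very ample, and linearize by $A^{r}\otimes A'$ with $r\gg 0$. If a geometric point $x$ is semistable, then $\mu^A(x,\lambda)\geq 0$ for all one-parameter subgroups $\lambda$. If $\mu^A(x,\lambda)>0$ for all nontrivial $\lambda$, then $x$ is stable.\end{lem}
\proof Conjugate $\lambda$ into the diagonal torus. On its cocharacters, $\mu^A(x,\cdot)$ and $\mu^{A'}(x,\cdot)$ are rational piecewise linear functions, determined by the sets of weights occurring in the coordinates of $x$. So only finitely many pairs of functions arise, in all characteristics together. For each pair both implications hold for large $r$.\endproof

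Let $\lambda$ be given by coordinates $x_0,\dots,x_n$ on $\PP^n_k$ and weights $w_0\geq\dots\geq w_n=0$ with mean $\overline{w}$. Set $w(P):=\min\{w_i: x_i(P)\neq 0\}$. For an integral curve $D\subset\PP^n$ let $w(D)$ be the value at its generic point, and set
$$e_{\lambda}(D):=2w(D)\deg D+\sum_P e_P .$$
Here $P$ runs over the normalization of $D$, and $e_P$ is the multiplicity of the ideal of $k[[t,z]]$ generated by the monomials $t^{w_i-w(D)}z^{ord_P(x_i)}$ with $x_i|_D\neq0$, that is, twice the area under its Newton polygon. Extend $e_\lambda$ linearly to cycles.

\begin{teo}\label{teoMumford} Taking the Chow form of the underlying cycle defines an equivariant morphism over $\Z$ from the Hilbert scheme of curves in $\PP^n$ to a projective space. The index of the Chow form of $C$ is $2\overline{w}\deg C-e_{\lambda}(C)$. The index of a point $P\in\PP^n$ is $\overline{w}-w(P)$.\end{teo}
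\proof Cf. \cite{GIT}, Ch. 5, \S 4, and \cite{Mum}, \S 2, in particular Theorem 2.9.\endproof

\begin{teo}\label{teoBergh} Let $\mathcal{X}$ be a smooth algebraic stack of finite presentation over $\Z$, with finite inertia, diagonalizable stabilizers and projective coarse space. Every open substack $U\subset\mathcal{X}$ which is a scheme is open in a smooth projective $\Z$-scheme.\end{teo}
\proof By \cite{Bergh}, Theorem 1.2, a sequence of blow-ups and root constructions turns $\mathcal{X}$ into a stack whose coarse space is smooth over $\Z$. The sequence is functorial for smooth stabilizer preserving morphisms. Applying this to $U\to\mathcal{X}$ and $U\to Spec(\Z)$ shows that it is trivial over $U$. A root construction does not change the coarse space. Blowing up an ideal $\mathcal{I}$ on a tame stack with coarse map $c$ replaces the coarse space by $Proj\bigoplus_m c_{\ast}\mathcal{I}^m$. So the coarse spaces remain projective.\endproof

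\subsection{The Siegel threefold}

Let $B$ be the complex moduli stack of curves of genus two and compact type. The Torelli map identifies it with $[Sp_4(\Z)\backslash\mathbb{H}_2]$. Fix a prime $p\geq 13$. The stabilizers of $B$ have order prime to $p$, so Poincar\'e duality holds on $B$ with coefficients in local systems of $\Z/p^m$-modules. Let $\VV$ be the standard representation of $Sp_4$ over $\Z_p$, seen also as the local system of first cohomology groups on $B$. Let $\Gamma\subset Sp_4(\Z)$ be the principal congruence subgroup of level $p$ and $B(p):=\Gamma\backslash\mathbb{H}_2$. We write $H^i_!$ for the image of $H^i_c$ in $H^i$.

\begin{teo}\label{teoVanish} If $E$ is an irreducible representation of $Sp_4$ in characteristic zero with strictly dominant highest weight, then $H^2(B,E)=0$. Moreover $H^2_c(B,\Q)=0$.\end{teo}
\proof The first assertion is a case of the vanishing theorem of \cite{LS}. Both can be read from \cite{Pet}, Theorem 2.1.\endproof

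\begin{teo}\label{teoSK} Assume there is a newform of weight $4$ on $\Gamma_0(p)$ with root number $-1$. Then $H^2_!(B(p),\C)\neq 0$.\end{teo}
\proof Let $\sigma$ be the associated cuspidal representation of $PGL_2$. Its archimedean root number is $1$, so $\sigma_p$ is the untwisted Steinberg representation. By \cite{Schmidt}, Theorem 3.1, if $S$ is a nonempty set of places where $\sigma$ is square integrable and $(-1)^{\#S}=\varepsilon(1/2,\sigma)$, then the Saito--Kurokawa lift $\Pi$ of $\sigma$ attached to $S$ is a cuspidal representation of $PGSp_4$. Take $S=\{p\}$. By the description of the local lifts in \cite{Schmidt}, $\Pi$ is unramified at the other primes and $\Pi_p$ is a constituent of an unramified principal series, so it has Iwahori fixed vectors. The component $\Pi_{\infty}$ is the nontempered member of its packet, which has cohomology with trivial coefficients of types $(1,1)$ and $(2,2)$ (see also \cite{Pet}). Finally, cuspidal cohomology injects into $H^{\ast}_!$ (cf. \cite{Borel}).\endproof

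\begin{cor}\label{corSK} We have $\dim H^2_!(B(p),\Q)\geq (p^2-1)/2$.\end{cor}
\proof Let $g$ be the genus of $X_0(p)$ and $\nu$ its number of elliptic points. The space $S_4(\Gamma_0(p))$ is new, has dimension $3g-1+\nu$, and is the space of sections of a line bundle with vanishing $H^1$. The Fricke involution has at most $2g+2$ fixed points, so its trace is at most $g+1$ by the holomorphic Lefschetz formula. Hence it has an eigenvalue $-1$, which in weight $4$ is the root number, as soon as $2g+\nu>2$. This holds for $p=13,17,19$, where $(g,\nu)=(0,4),(1,2),(1,2)$, and for $p\geq 23$, where $g\geq 2$.

So $H^2_!(B(p),\C)$ is a nonzero representation of $Sp_4(\F_p)$. It has no invariants by theorem \ref{teoVanish}. A nontrivial irreducible representation of this group has degree at least $(p^2-1)/2$ (cf. \cite{Sri}).\endproof

For $q=p^r$ let $T_q$ be the Weyl module of $Sp_4$ over $\Z_p$ with highest weight $(q-1)\rho$, the Steinberg module. It is self-dual of rank $q^4$. Set $\overline{G}:=PSp_4(\F_p)$.

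\begin{lem}\label{lemSteinberg} (i) $T_q$ is a direct summand of the algebraic representation $\VV^{\otimes n}$ for every even $n\geq 3(q-1)$.

(ii) At most $q^3$ weights $(m_1,m_2)$ of $T_q$, counted with multiplicity, have a given value of $m_1$, and likewise for $m_2$.

(iii) As $r\to\infty$, the $\overline{G}$-module $T_q/p$ is the sum of a free $\F_p[\overline{G}]$-module and a module of dimension $o(q^4)$.\end{lem}
\proof We use \cite{Jan}, II.3 and II.E. Summands of $\VV^{\otimes n}$ are tilting modules, and $T_q$ is the indecomposable tilting module of highest weight $(q-1)\rho$. This is the highest weight of $\VV^{\otimes(q-1)}\otimes(\Lambda^2\VV)^{\otimes(q-1)}$. Since $\Lambda^2\VV$ and the trivial module are summands of $\VV^{\otimes 2}$, (i) follows. By Weyl's formula the character of $T_q$ is a product of four strings of length $q$, one along each positive root, which gives (ii).

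By Steinberg's tensor product theorem $T_q/p\simeq (T_p/p)^{\otimes r}$ as a $\overline{G}$-module, and this module is projective. Let $\chi$ be the Steinberg character of $\overline{G}$. The projective cover of a simple module with Brauer character $\varphi$ occurs $|\overline{G}|^{-1}\sum_g\chi(g)^r\overline{\varphi(g)}$ times. As $\overline{G}$ is simple, $|\chi(g)|<p^4$ for $g\neq 1$. So the multiplicity is $q^4\varphi(1)/|\overline{G}|+o(q^4)$, whence (iii).\endproof

\section{A smooth projective model over the integers}\label{sez:Model}

Fix $n\geq 8$. Let $U_n\subset\overline{\mathcal{M}}_{2,n}$ be the open substack, over $\Z$, of curves of compact type on which every component of positive genus has at least $8$ special points. These curves have no nontrivial automorphisms, so $U_n$ is a scheme. This section proves the following

\begin{teo}\label{teoModel} The scheme $U_n$ is open in a connected smooth projective $\Z$-scheme $X_n$.\end{teo}

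For a curve $(C,p_1,\dots,p_n)$ in $U_n$, the sheaf $\omega_C(\sum p_i)$ has no $H^1$ and embeds $C$ in $\PP^n$ with degree $d:=n+2$. Let $H\subset Hilb(\PP^n)\times(\PP^n)^n$ be the reduced closure of the locus of smooth pointed curves embedded in this way. It is integral and contains the curves of $U_n$. For every geometric point $(C,p_i)$ of $H$, the scheme $C$ is connected of degree $d$, has $\chi(\OO_C)=-1$ and contains the $p_i$. The $p_i$ are linearly dependent, by the residue theorem and specialization.

We linearize as in lemma \ref{lemPerturb}, where $A$ has degree $2$ on the space of Chow forms and degree $3$ on each factor $\PP^n$. Thus
\begin{equation}\label{eqIndex}\mu^A=\Big(7+\frac{1}{n+1}\Big)\sum_j w_j-2e_{\lambda}(C)-3\sum_i w(p_i).\end{equation}
We write $L:=\OO_C(1)$ and $V:=H^0(\PP^n,\OO(1))$. For a linear subspace $W$ we let $n(W)$ be the number of indices $i$ with $p_i\in W$.

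\subsection{Curves of compact type}

\begin{prop}\label{propStable} The curves of $U_n$ are stable points of $H$.\end{prop}
\proof For a linear subspace $W$, and a point $P$ of a component not contained in $W$, let $o_P$ be the length at $P$ of the intersection of this component with $W$. Let $e^+(W)$ be twice the degree of the components contained in $W$, plus $\sum(2o_P-1)$, summed over the pairs of a component and a point with $o_P>0$.

Given $\lambda$, set $W_s:=\{x_s=\dots=x_n=0\}$ and $u_s:=w_{s-1}-w_s$ for $1\leq s\leq n$. Then $\sum w_j=\sum u_s\ell(W_s)$ and $\sum w(p_i)=\sum u_s n(W_s)$. The ideal defining $e_P$ on a component $D$ contains $t^{a_j}z^j$, where $a_j$ is the sum of the $u_s$ such that $D\not\subset W_s$ and $o_P(W_s)>j$. Hence $e_P\leq\sum_{j\geq0}(a_j+a_{j+1})$, and therefore $e_{\lambda}(C)\leq\sum u_se^+(W_s)$. By (\ref{eqIndex}) it suffices to show that
$$2e^+(W)+3n(W)\leq 7\ell(W)\qquad\text{for all } W\neq\PP^n.$$

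Remove the components contained in $W$ and normalize the remaining nodes which lie in $W$. Let $Y$ be a connected component of the result, of genus $h$. Let $b$ be the degree of the divisor cut on $Y$ by $W$, $\nu$ the number of points of its support, and $m$ the number of marked points of $Y$ outside $W$. Twisting $L|_Y$ by minus this divisor gives a globally generated line bundle $M$, of degree $\delta$. Summing over all $Y$ we have
$$2e^+(W)+3n(W)=7n+8-\sum(4\delta+2\nu+3m),\qquad n+1-\ell(W)\leq\sum h^0(M).$$
So it is enough to prove $4\delta+2\nu+3m\geq 7h^0(M)+1$ for each $Y$.

We have $\delta=2h-2+c-b$, where $c$ counts the marked points of $Y$ and the points where $Y$ was cut from $C$. Since $c-m\leq\nu\leq b$, we get $2\nu+3m\geq 3c-b=3\delta+6-6h+2b$. By Riemann--Roch it remains to see that
$$2b+h\geq 2+7h^1(M).$$
If $h^1(M)=0$ this holds, because either $b\geq 1$ or $Y=C$. Otherwise, as $M$ is globally generated and $Y$ is of compact type, $h^1(M)\leq 2$ and $h^1(M|_D)>0$ for some component $D$ of positive genus. Then $\deg M|_D\leq \deg\omega_D$, which forces $b\geq 8$.\endproof

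\subsection{Semistable curves}

From now on $(C,p_i)$ is a $k$-point of $H^{ss}$. For a linear subspace $W$ let $e(W)$ be the sum over the components $D$ of $C$, with their multiplicities, of $2\deg D$ if $D\subset W$, and of the degree of the pull back of $W$ to the normalization of $D$ otherwise. This is $e_\lambda(C)$ for weights $0$ and $1$. Since $\ell(W)<n+1$, formula (\ref{eqIndex}) gives
\begin{equation}\label{eqBasic} 2e(W)+3n(W)\leq 7\ell(W)\qquad\text{for all } W\neq\PP^n.\end{equation}
In particular $C_{red}$ spans $\PP^n$. Taking for $W$ a point, we see that the $p_i$ are distinct and that $C$ has multiplicity at most $3$ everywhere.

If we add to a curve an integral curve meeting it, then $\ell$ grows by at most the degree of the latter. Hence $h^0(Z,L)\leq\deg Z+1$ for every connected reduced curve $Z\subset C$. For the same reason every connected subscheme $Y\subset C$ of dimension one satisfies $n+1\leq\ell(Y)+d-\deg Y$, that is,
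\begin{equation}\label{eqSpan}\ell(Y)\geq\deg Y-1.\end{equation}

For a closed subscheme $Y\subset C$ let $I_Y\subset\OO_Y$ be the ideal of the marked points lying on $Y$. Call $Y$ \emph{special} if $H^1(Y,L\otimes I_Y)\neq 0$. By semicontinuity $C$ is special. The first step of the next proof is the adjunction argument of \cite{CFHR}.

\begin{lem}\label{lemMinimal} Let $Y$ be a minimal special subscheme. Then either $Y$ is a plane quartic, or $Y=C$ and
$$L\otimes I_C\simeq\omega_C,\qquad H^0(\OO_C)=k,\qquad H^1(L)=0,\qquad H^0(L)=V.$$
In both cases $Y$ is Cohen--Macaulay.\end{lem}
\proof By minimality $Y$ has no embedded or isolated points. Duality gives a nonzero map $s:L\otimes I_Y\to\omega_Y$. Every such map is injective. Indeed, if its kernel is $L\otimes J$, then $H^1(L\otimes I_Y/J)\neq 0$, so $J$ defines a special subscheme and $J=0$. Applying this to $fs$, for $0\neq f\in H^0(\OO_Y)$, shows that $H^0(\OO_Y)$ is a domain, hence is $k$. Let $\delta$ be the degree of $Y$, $g\geq 0$ its genus and $m$ its number of marked points. The cokernel of $s$ has finite length, so
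$$\delta\leq 2g-2+m.$$

Suppose $H^1(Y,L)=0$. Then the span $W$ of $Y_{red}$ has $\ell(W)\leq\delta+1-g$. If $W\neq\PP^n$, then $e(W)\geq 2\delta+1$ because $C$ is connected, and (\ref{eqBasic}) gives
$$4\delta+2+3(\delta+2-2g)\leq 7(\delta+1-g),$$
that is $g\leq -1$. So $W=\PP^n$ and $n+g\leq\delta\leq 2g-2+n$. Together with $\delta\leq n+2$ this forces $g=2$, $\delta=d$ and $m=n$. Thus $Y$ has the Hilbert polynomial of $C$, so $Y=C$ and $s$ is bijective. Also $V=H^0(L)$ by dimension.

Suppose $H^1(Y,L)\neq 0$. Every nonzero map $L\to\omega_Y$ is injective, since it is so on $L\otimes I_Y$. Hence the pairing $H^0(L)\times Hom(L,\omega_Y)\to H^0(\omega_Y)$ has no zero divisors, and $h^0(L)+h^1(L)\leq g+1$ as in Clifford's theorem. So $h^0(Y,L)\leq\delta/2+1$, and (\ref{eqSpan}) gives $\delta\leq 4$. As $Y$ is not a line, $h^0(Y,L)\geq 3$. Therefore $\delta=4$ and $Y$ lies in a plane.\endproof

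\begin{lem}\label{lemQuartic} The curve $C$ contains no plane quartic.\end{lem}
\proof Let $Y$ be one, in a plane $\Pi$. Let $Z_1,\dots,Z_t$ be the connected components of the reduced union of the other components of $C$, and choose $z_j\in Z_j\cap Y$. Then
$$n+1\leq 3+\sum(\ell(Z_j)-1)\leq 3+\sum\deg Z_j\leq n+1.$$
So $\ell(Z_j)=\deg Z_j+1$, the span of $Z_j$ meets $\Pi$ only in $z_j$, and these spans are independent modulo $\Pi$. Inequality (\ref{eqBasic}) for $\Pi$ gives $2t+3n(\Pi)\leq 5$, so $t+n(\Pi)\leq 2$. Hence the $z_j$ and the marked points outside $\bigcup Z_j$ are at most two distinct points, and they are linearly independent.

Take a nontrivial linear relation among the marked points. The sum of its terms supported on $Z_j$ is a multiple of $z_j$, and is therefore zero. So the marked points on some $Z_j$ are dependent. As $V\to H^0(Z_j,L)$ is onto, $Z_j$ is special. By lemma \ref{lemMinimal} it contains a plane quartic. Adding the other components of $Z_j$ to this quartic gives $\ell(Z_j)\leq\deg Z_j-1$, a contradiction.\endproof

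\begin{prop}\label{propStructure} The marked points are smooth, $C$ has planar singularities and $L\simeq\omega_C(\sum p_i)$. If $C$ is not reduced, then $C_{red}$ is a nodal tree of smooth rational curves and $C$ has exactly one multiple component. This is a line $R$ of multiplicity $2$, which meets the other components in $t\leq 3$ points.\end{prop}
\proof By the two lemmas $L\otimes I_C\simeq\omega_C$. So the maximal ideal $\mathfrak{m}$ at a marked point is a canonical module, and $End(\mathfrak{m})=\OO$. At a singular point we would have $End(\mathfrak{m})=Hom(\mathfrak{m},\OO)\neq\OO$. Thus the marked points are smooth, $C$ is Gorenstein and $L$ is as stated. The quotient of a local ring of $C$ by a general element of its maximal ideal is Gorenstein of length at most $3$, hence of the form $k[y]/y^j$. So the singularities are planar.

Suppose that the nilradical $N$ is nonzero, and let $R$ be defined by its annihilator. As $C$ is Gorenstein, $N\otimes L\simeq N\otimes\omega_C\simeq\omega_R$ and $\deg R=d-\deg C_{red}$. We have $H^1(\omega_R)\neq0$ and $H^1(C,L)=0$, and $V=H^0(C,L)$ injects into $H^0(C_{red},L)$. Hence
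$$n+2\leq h^0(C_{red},L)\leq\deg C_{red}+1=n+3-\deg R.$$
So $R$ is a line and, by Riemann--Roch, $C_{red}$ has genus $0$. Having planar singularities, it is a nodal tree. Finally (\ref{eqBasic}) for $W=R$ gives $2(4+t)\leq 14$.\endproof

\begin{prop}\label{propSmooth} The stack $[H^{ss}/G]$ is smooth over $\Z$. It is an open substack of the stack of all proper curves with $n$ distinct smooth marked points, and it contains $U_n$.\end{prop}
\proof The curve $C$ is a local complete intersection, so the obstructions to deforming $(C,p_i)$ lie in $H^1(T^1)$, where $T^1$ is the cokernel of $T_{\PP^n}|_C\to N_{C/\PP^n}$. This group vanishes if $C$ is reduced.

Otherwise let $J$ be the ideal of $R$ in $C$. Along $R$ the local equation of $C$ is $y^2$ or $xy^2$. Hence $J/J^2$ and $T^1|_R$ are line bundles on $R$, and $\Omega_C|_R$ is locally free of rank $2$. The map from $N\simeq\OO_R(-3)$ to $J/J^2$ has $t$ simple zeros. So $\deg J/J^2=t-3$ and $\deg\Omega_C|_R=t-5$. The exact sequence
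$$0\to(\Omega_C|_R)^{\vee}\to T_{\PP^n}|_R\to N_{C/\PP^n}|_R\to T^1|_R\to 0$$
and $\deg\omega_C|_R=1$ give $\deg T^1|_R=6-t\geq3$. Then $JT^1/J^2T^1$ is a quotient of $\OO_R(3)$, and $J^2T^1$ has finite support. Again $H^1(T^1)=0$.

Let $\mathcal{S}$ be the open part of the stack of pointed curves where the stack is smooth over $\Z$, the curve is Gorenstein of genus $2$ with $h^0(\OO)=1$, and $\omega(\sum p_i)$ is very ample with no $H^1$. Let $H'\to\mathcal{S}$ be the $G$-torsor of embeddings by this sheaf. It maps to $Hilb(\PP^n)\times(\PP^n)^n$ by a monomorphism. Over the reduced scheme $H^{ss}$ the sheaves $\OO(1)$ and $\omega(\sum p_i)$ agree on all fibers, so they differ by a line bundle from the base. This gives an immersion $H^{ss}\to H'$. By proposition \ref{propStable} its image contains the open set of smooth curves, which is dense in it. Since $H'$ is regular, the immersion is open. The last assertion is again proposition \ref{propStable}.\endproof

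\subsection{Automorphisms}

Normalize all separating nodes of $C$, and call the resulting connected curves the \emph{pieces} of $C$. They form a tree. A piece $D$ has $h^0(\OO_D)=1$, and $H^0(\omega_C)=\bigoplus H^0(\omega_D)$. The \emph{special points} $q_1,\dots,q_s$ of $D$ are its marked points and the branches of separating nodes on it, so that $L|_D=\omega_D(\sum q_j)$. The part of the next lemma concerning base points on reduced curves goes back to \cite{Cat}.

\begin{lem}\label{lemPieces} A piece of genus $0$ is $\PP^1$ and has $s\geq 3$. If $D$ is a piece of positive genus, then:

(i) no smooth point and no whole component of $D$ lies in the base locus of $\omega_D$;

(ii) $s\geq 4$;

(iii) every nonzero $\eta\in H^0(\omega_D)$ is nonzero at two special points at least.\end{lem}
\proof Suppose first that $D$ is reduced. Two complementary subcurves of $D$ meet in length at least $2$, since length $1$ would give a separating node. If a smooth point $q$ is a base point of $\omega_D$, there is a function whose only pole is a simple one at $q$. It maps the component through $q$ isomorphically onto $\PP^1$. It is constant on each connected component of the rest, which therefore meets the first component in length $1$. So there is no rest and $D=\PP^1$, with $s\geq3$ because $L$ is ample. If $D\neq\PP^1$, adjunction shows that $\omega_D$ has nonnegative degree on each component.

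If $D$ is not reduced, it consists of the double line and $t$ smooth rational curves meeting it. The sheaf $\omega_D$ has degree $1$ on $R$ and is trivial on the others, so $D$ has genus $2$. Since $V$ injects into $H^0(C_{red},L)$, restriction identifies $H^0(\omega_D)$ with $H^0(R,\OO(1))$. This completes the proof of the first assertion and of (i).

Let $\eta\neq 0$. As an element of $V$ it defines a hyperplane containing all marked points. Let $Y$ be the cycle of the components not contained in this hyperplane, all of which belong to $D$. Then (\ref{eqBasic}) reads $4d-2\deg Y+3n\leq 7n$, so $\deg Y\geq 4$. If $D$ has genus $2$, apply (\ref{eqBasic}) also to the zero locus of $H^0(\omega_D)$, which has $\ell=n-1$. It contains the $q_j$ and all other pieces, of total degree $n-s$. So $2(2n-s)+3n\leq 7(n-1)$ and $s\geq 4$.

Let $D$ be reduced. The zero scheme of $\eta|_Y$ has length $z:=\deg\omega_D|_Y\leq\deg\omega_D\leq 2$. It contains the intersection of $Y$ with the rest of $D$, and $Y$ carries $\deg Y-z$ special points. In genus $1$ it follows that $Y=D$, that $s\geq 4$ and that $\eta$ vanishes nowhere. In genus $2$, either $Y=D$ and $\eta$ vanishes at no more than two of the special points, or $Y\neq D$ and $\eta$ vanishes at none of the special points of $Y$, of which there are at least two. If $D$ is not reduced, $Y$ consists of $2R$ and of rational curves on which $\eta$ has no zero, and these carry $\deg Y-2\geq2$ special points.\endproof

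\begin{prop}\label{propAut} The action on the tangent lines at the special points of the pieces embeds the group scheme $Aut(C,p_i)$ in a torus. In particular it is diagonalizable.\end{prop}
\proof Every leaf of the tree of pieces carries marked points, so automorphisms act trivially on the tree. A node is a reduced component of the singular scheme. Hence an automorphism over any $k$-algebra preserves each separating node, lifts to its blow-up, and induces automorphisms of the pointed pieces, which determine it.

Let $\gamma$ be an automorphism of $(D,q_j)$, over a $k$-algebra, acting trivially on the tangent lines at the $q_j$. Let $\eta\in H^0(\omega_D(q_i+q_j))$. Then $\gamma^{\ast}\eta-\eta$ has no residues, and it vanishes at $q_l$ for $l\neq i,j$. Call $\{i,j\}$ \emph{good} if no nonzero section of $\omega_D$ vanishes at all these $q_l$. For a good pair we get $\gamma^{\ast}\eta=\eta$.

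By lemma \ref{lemPieces}, evaluation embeds $H^0(\omega_D)$ in $k^s$, the quotient has dimension at least $2$, and the basis vectors of $k^s$ have nonzero images in it. A pair is good exactly when the two images are independent. So the good pairs form a connected graph on $\{1,\dots,s\}$, and the corresponding spaces $H^0(\omega_D(q_i+q_j))$ span $H^0(D,L)$. As $L$ is very ample, $\gamma$ is the identity.\endproof

\subsection{Construction of the model}

Stabilizers of positive dimension may remain, and we remove them by varying the linearization. Let $\psi_i$ be the cotangent line at $p_i$. For $S\subset\{1,\dots,n\}$, a \emph{node of type $S$} is a separating node one side of which has genus $0$ and carries exactly the marked points indexed by $S$. Since every piece has at least three special points, $C$ has at most one such node.

\begin{lem}\label{lemDelta} The curves with a node of type $S$ form an invariant Cartier divisor $\Delta_S\subset H^{ss}$. At such a curve, the fiber of $\OO(\Delta_S)$ is the tensor product of the tangent lines to the two branches of the node.\end{lem}
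\proof In the scheme of nodes of the universal curve, which is unramified over $H^{ss}$, those of type $S$ form an open subscheme. We check that it is proper over $H^{ss}$. Take a family over a discrete valuation ring with a node of type $S$ in the generic fiber, and let $Z$ and $Z'$ be the specializations of the side of genus $0$ and of the other side. Sections of $\omega$ on the special fiber $C$ lift to the family, so they vanish on $Z$. By lemma \ref{lemPieces}, $Z$ is a connected union of pieces of genus $0$. These have multiplicity one in $C$, so $Z$ and $Z'$ share no component, and $Z$ carries exactly the marked points in $S$. If they meet in $b$ nodes, then $\#S-1=\deg Z=\#S+b-2$. So $b=1$, as required.

Thus the scheme of nodes of type $S$ is a closed subscheme of $H^{ss}$, locally defined by the smoothing parameter of the node. By proposition \ref{propSmooth} it is a smooth divisor, with normal space the stalk of $T^1$ at the node. This stalk is the stated tensor product.\endproof

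\begin{proof}[Proof of Theorem \ref{teoModel}] Let $\mathbb{G}_m$ act nontrivially on $(C,p_i)$. It acts trivially on the pieces of genus $0$. By proposition \ref{propAut} it has nonzero weight at a special point of a piece $D$ of positive genus. If $D$ has genus $1$, the weight is the same at all its special points, since $\omega_D$ is trivial. So we may assume that the point is a marked point or a branch of a node of some type $S$. Hence one of the line bundles $\psi_i$, $\OO(\Delta_S)$ has nonzero weight.

Up to conjugation, the maximal tori of the stabilizers belong to a finite list of subtori of the diagonal torus. The fixed locus of each in $H^{ss}$ has finitely many connected components, and on each component the characters of our line bundles are constant. So there is a tensor product $M$ of powers of the $\psi_i$ and $\OO(\Delta_S)$ on whose fiber every stabilizer of positive dimension acts by a character of infinite order.

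Let $\pi:H^{ss}\to Q$ be the quotient and $Q':=Proj_Q\bigoplus_m(\pi_{\ast}M^m)^G$. It is projective over $\Z$ by theorem \ref{teoSeshadri}. Let $H^M\subset H^{ss}$ be the open set where some invariant section of a positive power of $M$, defined over an affine open set of $Q$, does not vanish. The morphism $H^M\to Q'$ is affine and identifies $\OO_{Q'}$ with the invariant functions. By the choice of $M$ the stabilizers on $H^M$ are finite. So $\mathcal{X}:=[H^M/G]$ has finite inertia and coarse space $Q'$. It is smooth with diagonalizable stabilizers by propositions \ref{propSmooth} and \ref{propAut}.

A closed point of $U_n$ corresponds to a free orbit which is closed in $H^{ss}$, by proposition \ref{propStable}. On this orbit $M$ has a nowhere vanishing invariant section, a power of which lifts by theorem \ref{teoSeshadri} (ii). So $U_n\subset\mathcal{X}$. We conclude by theorem \ref{teoBergh}, keeping the connected component which contains $U_n$.\end{proof}

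\section{Torsion classes}

We now work over $\C$, with a fixed prime $p\geq 13$. Implied constants depend only on $p$.

\subsection{Interior cohomology at level $p$}

A class in $H^2_!(B(p),\Q)$ need not give one in $H^2_!(B(p),\F_p)$, because of torsion at the boundary. We first bound this torsion. Let $\partial$ be the boundary of the Borel--Serre compactification of $B(p)$ (cf. \cite{BS}).

\begin{lem}\label{lemBoundary} We have $\dim H^1(\partial,\F_p)\leq\dim H^1(\partial,\Q)+6p+3$.\end{lem}
\proof The Tits building is the incidence graph of the lines $\Z e$ and the Lagrangian planes $\Lambda$ which are summands of $\Z^4$. The space $\partial$ is its homotopy quotient by $\Gamma$. So for any coefficient group $K$, the group $H^1(\partial,K)$ has the $H^1$ of the quotient graph as a subgroup. The quotient is the group of $\Gamma$-invariant families of homomorphisms $f_e:\Gamma_e\to K$, $f_{\Lambda}:\Gamma_{\Lambda}\to K$ on the stabilizers which agree on $\Gamma_e\cap\Gamma_{\Lambda}$ for $e\in\Lambda$.

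Take $K=\F_p$. Let $\tau_e$ be the transvection along a primitive vector $e$, and set $F(e):=f_e(\tau_e^p)$. This depends only on the $\Gamma$-orbit of $e$, that is, on $e$ modulo $p$. The unipotent radical $N_{\Lambda}$ of $\Gamma_{\Lambda}$ is isomorphic to the group of symmetric tensors in $\Lambda\otimes\Lambda$, with $\tau_e^p$ corresponding to $e\otimes e$. Hence $F$ restricts to a quadratic form on every Lagrangian plane of $\F_p^4$.

Suppose $F=0$. Then the family vanishes on every $N_{\Lambda}$. The unipotent radical $N_e$ of $\Gamma_e$ is generated by its intersections with the $N_\Lambda$ for $\Lambda\ni e$, and $\Gamma_e\cap\Gamma_{\Lambda}=N_eN_{\Lambda}$. So the family vanishes on all edge stabilizers. The quotient of a vertex stabilizer by the subgroup generated by its edge stabilizers is the fundamental group of the compact modular curve $X(p)$, whose abelianization is free. So the family lifts to one with values in $\Z$. Thus every class with $F=0$ is the reduction of an integral class.

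It remains to see that $F$ is determined by $6p+3$ values. On an isotropic line of $\PP^3(\F_p)$ it is determined by its values at three points. Choose an isotropic line $l$ and three points $e_1,e_2,e_3$ on it. On each of the $p$ other isotropic lines through each $e_i$ choose two more points. These $6p+3$ points determine $F$ on the three planes $e_i^{\perp}$. A point $x$ outside these planes lies on an isotropic line disjoint from $l$, because $x^{\perp}\cap l$ is a single point. This line meets the three planes in three distinct points, so $F(x)$ is determined too.\endproof

\begin{prop}\label{propLevel} We have $\dim H^2_!(B(p),\F_p)>\dim H^1(B(p),\F_p)$.\end{prop}
\proof The group $\Gamma$ has cohomological dimension $4$ (cf. \cite{BS}), so $H^1_c(B(p),K)=H_5(B(p),K)=0$ for every field $K$. The long exact sequence of the boundary gives
$$h^2_!(B(p),K)-h^1(B(p),K)=h^2_c(B(p),K)-h^1(\partial,K).$$
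For $K=\Q$ the left side is at least $(p^2-1)/2$, by corollary \ref{corSK} and because $\Gamma$ has finite abelianization. On passing from $\Q$ to $\F_p$ the number $h^2_c$ does not decrease, so by lemma \ref{lemBoundary} the right side drops by at most $6p+3$. For $p\geq 13$ we have $(p^2-1)/2>6p+3$.\endproof

\subsection{From level $p$ to large weight}

We write $\beta$ for the connecting homomorphism of a sequence $0\to T\xrightarrow{p}T\to T/p\to 0$ of coefficients, where $T$ is free over $\Z_p$. Consider the composite
$$\theta_q:H^2_c(B,T_q/p)\longrightarrow H^2(B,T_q/p)\stackrel{\beta}{\longrightarrow}H^3(B,T_q)[p].$$

\begin{prop}\label{propTheta} There is $c>0$ such that $\theta_q$ has rank at least $cq^4$ for all large $q$.\end{prop}
\proof The group $H^2(B,T_q)$ is finite by theorem \ref{teoVanish}. So the kernel $H^2(B,T_q)/p$ of $\beta$ has the same dimension as $H^2(B,T_q)[p]$, which is a quotient of $H^1(B,T_q/p)$. Hence
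$$rank(\theta_q)\geq h^2_!(B,T_q/p)-h^1(B,T_q/p).$$
The right side is additive for direct sums of coefficient modules, and its absolute value is bounded by a constant times their dimension. For the module $\F_p[\overline{G}]$ it equals $h^2_!(B(p),\F_p)-h^1(B(p),\F_p)$ by Shapiro's lemma, and this is positive by proposition \ref{propLevel}. Now apply lemma \ref{lemSteinberg} (iii).\endproof

\subsection{Linking numbers on $X_n$}

Let $n\geq 36$ and let $f:Y\to B$ be the $n$-th fiber power of the universal curve. The hyperelliptic involution $\iota$ acts by $-1$ on $H^1$ of each curve and trivially on $H^0$ and $H^2$. By the K\"unneth formula, $\VV^{\otimes n}[-n]$ is the summand of $Rf_{\ast}\Z_p$ on which the involution of each factor acts by $-1$. So $H^i_c(B,\VV^{\otimes n}/p^m)$ is the \emph{anti-invariant} part of $H^{n+i}_c(Y,\Z/p^m)$. Up to sign this identification respects $\beta$. It also turns the integral over $Y$ of a cup product into the integral over $B$, taken with the intersection form on $\VV^{\otimes n}$.

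Let $\Sigma\subset Y$ be the closed set of points $(C,x_1,\dots,x_n)$ such that, on some component of $C$, those $x_i$ which are smooth points of $C$ lie in at most $7$ orbits of $\iota$. Let $U\subset\overline{\mathcal{M}}_{2,n}$ be the set of curves of compact type whose image in $Y$ is not in $\Sigma$. Then $U\to Y\setminus\Sigma$ is proper and birational, and $U$ is open in $U_n(\C)$, hence in $X_n(\C)$.

The locus of reducible curves in $B$ is doubly covered by $B':=\mathcal{M}_{1,1}\times\mathcal{M}_{1,1}$. Over $B'$ the curve is $E_1\cup E_2$ and $\VV=\VV_1\oplus\VV_2$, so that
$$\VV^{\otimes n}=\bigoplus_{S_1\sqcup S_2=\{1,\dots,n\}}\VV_1^{\otimes S_1}\otimes\VV_2^{\otimes S_2}.$$
Let $\mathbb{W}$ be the sum of the terms with $\#S_1\leq 16$ or $\#S_2\leq 16$.

\begin{defi} A class in $H^i_c(B,\VV^{\otimes n}/p^m)$ is admissible if its image in $H^i_c(B',\mathbb{W}/p^m)$ is zero.\end{defi}

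\begin{lem}\label{lemLift} An admissible class $a$ comes from $H^{n+i}_c(Y\setminus\Sigma,\Z/p^m)$.\end{lem}
\proof We must show that $a|_{\Sigma}=0$. The part of $\Sigma$ over smooth curves has dimension at most $10$, so it has no compactly supported cohomology in degree $n+i$. As $p$ is odd, it is therefore enough to show that $a$ vanishes on $\Sigma\times_BB'$. The set $\Sigma$ is stable under the $n$ involutions. The locus where some $x_j$ is the node is a union of strata each fixed pointwise by one of them, so removing it does not change anti-invariant cohomology with compact supports.

What remains of $Y\times_BB'$ is the disjoint union of the products $(E_1^{\circ})^{S_1}\times(E_2^{\circ})^{S_2}$, where $E_j^{\circ}$ is the punctured universal elliptic curve. On such a product $a$ is given by its component in $\VV_1^{\otimes S_1}\otimes\VV_2^{\otimes S_2}$. As $a$ is admissible, we may assume $\#S_1,\#S_2\geq 17$. The product meets $\Sigma$ in
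$$\big(P_1\times(E_2^{\circ})^{S_2}\big)\cup\big((E_1^{\circ})^{S_1}\times P_2\big),$$
where $g_j:P_j\to\mathcal{M}_{1,1}$ has fibers of dimension at most $7$. The intersection of the two parts has dimension at most $16$. Since $n+i\geq 34$, the Mayer--Vietoris sequence allows us to treat each part separately.

Restriction to the part involving $P_j$ is induced by an exterior product of two morphisms, one of which is
$$(\VV_j^{\otimes S_j}/p^m)[-\#S_j]\longrightarrow Rg_{j!}\,\Z/p^m$$
in the derived category of $\mathcal{M}_{1,1}$. This morphism is zero. Indeed its target lies in degrees at most $14$, the base has cohomological dimension at most $2$, and $\#S_j\geq17$.\endproof

\begin{teo}\label{teoMain} For every prime $p\geq 13$ there is $c_p>0$ such that, for all large even $n$, the smooth projective $\Z$-scheme $X_n$ satisfies
$$\dim_{\F_p}H^{n+3}(X_n(\C),\Z)[p]\geq c_p\,n^4.$$\end{teo}
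\proof Let $q$ be the largest power of $p$ with $3(q-1)\leq n$, so that $q>n/(3p)$. By lemma \ref{lemSteinberg} (i), $T:=T_q$ is the image of an idempotent of $\VV^{\otimes n}$. The adjoint idempotent realizes $T^{\vee}\simeq T$ as a summand in perfect duality with it.

We first check that most classes are admissible. The projection $\VV^{\otimes n}\to\mathbb{W}$ commutes with the maximal torus of $SL_2\times SL_2\subset Sp_4$. Every weight $(m_1,m_2)$ of $\mathbb{W}$ has $|m_1|\leq 16$ or $|m_2|\leq 16$. By lemma \ref{lemSteinberg} (ii), the image of $T/p^m$ in $\mathbb{W}/p^m$ is a local system on $B'$ whose stalk has at most $66q^3$ generators. Its cohomology groups with compact supports then have $O(q^3)$ generators, uniformly in $m$ and $n$. So the quotient of $H^i_c(B,T/p^m)$ by the admissible classes has $O(q^3)$ generators. The same holds for $T^{\vee}$.

Write $X:=X_n(\C)$. For an admissible class $a$, choose a lift as in lemma \ref{lemLift}, pull it back to $U$ and extend it by zero to a class $a_X$ on $X$. On the space $\mathcal{A}$ of admissible classes in $H^2_c(B,T/p)$ we choose the lifts linearly. This gives a linear map
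$$\Phi:\mathcal{A}\to H^{n+3}(X,\Z_p)[p],\qquad a\mapsto\beta(a_X).$$
Let $b\in H^3_c(B,T^{\vee}/p^m)$ be admissible. Proper pull back and extension by zero commute with $\beta$ and with cup products, and $U\to Y\setminus\Sigma$ has degree one. Hence, in $\Z/p^m$,
\begin{equation}\label{eqLink}\int_X\Phi(a)\cup b_X=\pm\int_Y\beta(a)\cup b=\pm\int_B\theta_q(a)\cup b.\end{equation}

Choose $m$ so large that the torsion of $H^3(B,T)$ injects into $H^3(B,T/p^m)$. The latter group is dual to $H^3_c(B,T^{\vee}/p^m)$, so the annihilator in it of the admissible classes has $O(q^3)$ generators. By (\ref{eqLink}) this annihilator contains $\theta_q(\ker\Phi)$, which therefore has dimension $O(q^3)$. As $\mathcal{A}$ has codimension $O(q^3)$, proposition \ref{propTheta} gives
$$rank(\Phi)\geq rank(\theta_q)-O(q^3)\geq cq^4-O(q^3).$$
Since $H^{n+3}(X,\Z_p)[p]=H^{n+3}(X,\Z)[p]$, the theorem follows.\endproof

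\begin{cor}\label{corMain} Let $A$ be a finite abelian group whose exponent is squarefree and has no prime factor below $13$. Then there is a scheme $X$, smooth and projective over $\Z$ with geometrically connected fibers, such that $A$ embeds in $H^{\ast}(X(\C),\Z)$.\end{cor}
\proof Take $X=X_n$ with $n$ even and large enough for each prime dividing the order of $A$. The generic fiber is geometrically connected, because $U_n(\C)$ is connected and dense in $X_n(\C)$. Since $X_n$ is smooth and proper, so are all the fibers.\endproof

\end{document}
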